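\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\boldsymbol{\beta}}
\DeclareMathOperator{\lcm}{lcm}

\title[Balanced semiprimes and the Carmichael function]{Bounded gaps between balanced semiprimes and consecutive values of the Carmichael function}
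\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11N05 (primary), 11N36, 11A25, 11B30 (secondary)}

\begin{document}

\begin{abstract}
We solve two problems on neighbouring integers with two large prime factors. First, we prove that there are bounded gaps between RSA integers, the products $pq$ of primes with $p<q\leq 2p$. In fact, for some fixed $h\geq 1$ the equation $p_1p_2-p_3p_4=h$ has infinitely many solutions in primes of asymptotically equal size. Second, we prove that the Carmichael function satisfies $\lambda(n)=\lambda(n+1)$ for infinitely many $n$, and likewise for every other shift. Both results come from a second moment argument in which the primes are moved by unipotent elements of $\mathrm{SL}_2(\Z)$. The argument is made possible by a transference principle for multiplicative patterns in the shifted primes.
\end{abstract}

\maketitle

\section{Introduction}

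This paper concerns the equation
\begin{equation}\label{main-eq}
Bp_1p_2-Ap_3p_4=h,
\end{equation}
where $A,B,h$ are fixed natural numbers and $p_1,\dots,p_4$ are primes of roughly the same size. We construct infinitely many solutions for suitable $A,B,h$, and use them to settle two problems.

\subsection{A bounded gaps result}

Goldston, Graham, Pintz and Y{\i}ld{\i}r{\i}m~\cite{ggpy} proved that two products of two distinct primes differ by at most $6$ infinitely often. Their theorem was extended by Thorne~\cite{thorne} and, after the work of Zhang~\cite{zhang} and Maynard~\cite{maynard} on primes, by Sono~\cite{sono} and by Liu, Park and Song~\cite{lps}. Pintz~\cite{pintz} studied the same question for the union of the primes with a set of $\eps$-balanced integers, whose prime factors have nearly equal \emph{logarithms}.

These arguments need the set in question to make up a positive proportion of the integers that survive a sieve. This fails once the two prime factors are themselves required to be comparable. For fixed $r>1$, the number of \emph{RSA integers} $pq\leq X$ with $p<q\leq rp$ is asymptotic to $2X\log r/\log^2X$; see~\cite{decker, moree}. They are thus sparser than the primes by a factor of $\log X$, and are about as rare as twin primes are expected to be. The methods developed for correlations of multiplicative functions~\cite{tao, openai} see an integer only up to its small prime factors, and do not appear to reach this set either. Our first result, proved in Section~\ref{rsa-sec}, shows that it nevertheless has bounded gaps.

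\begin{theorem}[Bounded gaps between balanced semiprimes]\label{rsa-thm}
There is a natural number $h$ with the following property. For every $\eps>0$, the equation
$$p_1p_2-p_3p_4=h$$
has infinitely many solutions in distinct primes with $\max_i p_i\leq(1+\eps)\min_i p_i$.
\end{theorem}

Equivalently, there are infinitely many $2\times 2$ matrices of determinant $h$ whose entries are primes of almost the same size. For matrices of larger order with prime entries and given determinant, see~\cite{nevo}.

We outline the proof. For integers $M,\alpha,\beta$, the linear map
\begin{equation}\label{unipotent}
(c,c')\mapsto(c+M\alpha\ell,\ c'+M\beta\ell),\qquad \ell=c'\alpha-c\beta,
\end{equation}
has determinant one. We fix many vectors $(c_i,c_i')$, and look for one such map that sends two of them to vectors with prime coordinates. If each vector succeeded with probability bounded below, the pigeonhole principle would finish the argument. The actual probability tends to zero, so we first replace the primes by a dense model, as in the work of Green and Tao~\cite{gt}.

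There are two obstacles to doing so. The first is that~\eqref{unipotent} is not an additive pattern. It is, however, a pattern in the shifted primes $p-c$ that is invariant under dilation of $M$. We therefore let $M$ range over a multiplicative F{\o}lner set of highly divisible integers, a device familiar from multiplicative Ramsey theory (see, e.g.,~\cite{fkm}), and take $\alpha,\beta,\ell$ to be smooth numbers of size $\log^{O(1)}M$. The resulting shifts have no useful additive structure, so we use a generalized von Neumann inequality that requires none (Proposition~\ref{gvn}). Like the inequalities in~\cite{cgs, manners}, it applies Cauchy--Schwarz to successively larger configurations.

The second obstacle is a threat of circularity. The number of vectors $(c_i,c_i')$ depends on the density of the primes inside their sieve majorant, and that density depends on how many correlations of the majorant we must evaluate. We keep the latter number absolutely bounded by using models that are controlled only in $L^2$. Such models were used in Roth's theorem in the primes by Helfgott and de Roton~\cite{hdr}.

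\begin{remark}
The proof gives a computable but enormous upper bound for $h$, and does not identify any particular admissible value. In particular it says nothing about $h=2$.
\end{remark}

\subsection{Consecutive equal values of the Carmichael function}

Let $\lambda(n)$ denote the exponent of the group $(\Z/n\Z)^\times$, whose order is $\varphi(n)$. Erd\H{o}s~\cite{erdos} conjectured that $\varphi(n)=\varphi(n+1)$ infinitely often. This is open, although Ford~\cite{ford} deduced from the Maynard--Tao theorem that $\varphi(n)=\varphi(n+h)$ has infinitely many solutions whenever $h$ is a multiple of a certain explicit constant. The equation $\tau(n)=\tau(n+1)$ for the divisor function was solved by Heath-Brown~\cite{hb}; see also~\cite{ggpy2}. For $\lambda$, the relative sizes of consecutive values were studied by Doyon and Luca~\cite{doyon}, and upper bounds for the length of a run of equal values are given in~\cite{lls}. As far as we know, it had not been shown that runs of length two occur infinitely often.

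The usual construction with two primes cannot show this. If $1+Am$ and $1+(A+1)m$ are large primes, then $A(1+(A+1)m)$ and $(A+1)(1+Am)$ are consecutive, but the largest prime factor of $A(A+1)$ divides their $\lambda$-values to different powers. With four primes this obstruction disappears. For instance,
$$2(1+3m)(1+4m)-(1+2m)(1+12m)=1,$$
and both products have $\lambda$-value $12m$ when the four linear factors are prime. We cannot treat any one such identity, but in Section~\ref{lambda-sec} we show that a suitable family of them produces solutions.

\begin{theorem}[Equal values of $\lambda$]\label{lambda-thm}
There are infinitely many $n$ with $\lambda(n)=\lambda(n+1)$. More generally, for every natural number $h$ there are infinitely many $n$ with $\lambda(n)=\lambda(n+h)$.
\end{theorem}

Apart from classical results on primes in progressions, the only deep input to either theorem is Lachand's asymptotic for smooth values of linear forms (Theorem~\ref{lachand}). Other patterns in the shifted primes that mix sums and products are studied in~\cite{rt}.

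\subsection{Notation}

The asymptotic parameter is $y$. It tends to infinity along a sequence, which we may replace by a subsequence. An object is \emph{fixed} if it does not depend on $y$. The notations $O(\cdot)$, $\ll$ and $o(\cdot)$ may depend on all fixed objects, whereas an \emph{absolute} constant depends on nothing.

The letters $p,q$ denote primes, and $v_p$ is the $p$-adic valuation. A natural number is \emph{$y$-smooth} if its prime factors are all at most $y$. A positive rational is \emph{coprime} to $S$ if its numerator and denominator are. The Dickman function is $\rho$.

Random variables are written in boldface, and $\Prob,\E$ denote probability and expectation. For real functions on a finite set $G$ we put $\langle F,F'\rangle=|G|^{-1}\sum_{g\in G}F(g)F'(g)$ and $\|F\|_2=\langle F,F\rangle^{1/2}$.

\section{A criterion for prime quadruples}\label{criterion-sec}

Both theorems will be deduced from Theorem~\ref{criterion} below, whose statement needs some preparation. Fix natural numbers $S\mid Q$ with $\varphi(S)\geq S/2$, and fix $0<\theta\leq 1$. A \emph{centre} is a fixed natural number all of whose prime factors divide $S$. Put
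$$x\coloneqq\exp(y^6),\qquad L\coloneqq\lfloor\log^2y\rfloor,\qquad \mathcal P\coloneqq\{p\leq y:p\nmid S\},\qquad G\coloneqq(\Z/L\Z)^{\mathcal P}.$$
If $r$ is a positive rational composed of primes in $\mathcal P$, let $[r]\in G$ be the vector $(v_p(r)\bmod L)_{p\in\mathcal P}$. Conversely, for $g\in G$ let
$$n(g)\coloneqq\prod_{p\in\mathcal P}p^{g_p},$$
where each coordinate $g_p$ is represented by an integer in $(L,2L]$. The map $n$ is injective, and $\log n(g)\ll Ly$. Let $\mm$ be uniform on the integers in $(x,2x]$, and let $\zz$ be uniform on $G$ and independent of $\mm$.

If $r,r'$ are rationals as above with numerators and denominators of size $y^{O(1)}$, then $\sum_p|v_p(r)|\ll\log y=o(L)$, and similarly for $r'$. Hence, for large $y$,
\begin{equation}\label{no-wrap}
[r]=[r']\implies r=r',\qquad\text{and}\qquad \Prob\big(n(\zz+[r])\neq r\,n(\zz)\big)\ll\frac{\log y}{L}=o(1).
\end{equation}

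A \emph{random function} will always mean a function $G\to\R$ that is determined by $\mm$. Set $D\coloneqq 2^{1100}$.

\begin{proposition}[Sieve weights]\label{weights}
There are absolute constants $0<\delta<1$ and $u\geq 2$, and a sequence of $y$ tending to infinity, along which one can attach to each centre $c$ two random functions $f_c,\nu_c$ obeying the following axioms, uniformly in the elements of $G$ that appear.
\begin{itemize}
\item[(i)] We have $0\leq f_c\leq\nu_c$, and $f_c(g)=0$ unless $c+\mm\,n(g)$ is prime.
\item[(ii)] We have $\E f_c(g)\geq\delta$ once $y$ is large.
\item[(iii)] If $k\leq D$, $c_1,\dots,c_k$ are centres, and $g_1,\dots,g_k\in G$ are distinct, then
$$\E\,\nu_{c_1}(g_1)\cdots\nu_{c_k}(g_k)=1+o(1).$$
\item[(iv)] If the $g_j$ are not assumed distinct, the same expectation is $O(y^{u-1})$.
\end{itemize}
\end{proposition}

We verify these axioms in Section~\ref{axiom-sec}, and assume them until then. Put $N\coloneqq y^u$ and
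$$\mathcal A\coloneqq\{\alpha\in[N,(1+\theta)N]\cap\Z:\ \alpha\equiv 1\ (\mathrm{mod}\ Q),\ \alpha\text{ is $y$-smooth}\}.$$
For a fixed positive rational $r$ coprime to $S$, and a centre $c$, define
$$P_rF(z)\coloneqq\frac1{|\mathcal A|}\sum_{\alpha\in\mathcal A}F(z+[r\alpha]),\qquad \UU_{c,r}\coloneqq P_rf_c(\zz).$$
Informally, $\UU_{c,r}$ is the normalized density of primes among the numbers $c+Mr\alpha$ with $\alpha\in\mathcal A$, where $M=\mm\,n(\zz)$.

\begin{theorem}[From pairs to quadruples]\label{criterion}
Fix $0<\eta\leq 1$ and an integer $K\geq 72\eta^{-3}$. For $1\leq i\leq K$ fix centres $c_i,c_i'$, positive rationals $r_i,r_i'$ coprime to $S$, and a linear form $\ell_i(\alpha,\beta)$ with integer coefficients. Suppose that
\begin{itemize}
\item[(a)] the forms $\alpha,\beta,\ell_1,\dots,\ell_K$ are pairwise non-proportional;
\item[(b)] each $\ell_i$ is positive on $[1,1+\theta]^2$, and $\ell_i(1,1)$ is coprime to $S$;
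\item[(c)] $\E\,\UU_{c_i,r_i}\UU_{c_i',r_i'}\geq\eta$ for each $i$.
\end{itemize}
Then for large $y$ there are indices $i\neq j$, elements $\alpha,\beta\in\mathcal A$, and a multiple $M>x$ of $\prod_{p\in\mathcal P}p^L$, such that the four numbers
\begin{equation}\label{four}
p_k=c_k+Mr_k\alpha\,\ell_k(\alpha,\beta),\qquad p_k'=c_k'+Mr_k'\beta\,\ell_k(\alpha,\beta)\qquad(k=i,j)
\end{equation}
are distinct primes.
\end{theorem}

It is essential for the applications that $\delta$ does not depend on $K$.

\subsection{Majorants and smooth numbers}

A \emph{majorant} is one of the functions $1$, $\nu_c$ or $(1+\nu_c)/2$, where $c$ is a centre. Axioms (iii) and (iv) will be used only through the next lemma.

\begin{lemma}\label{indep}
Let $k\leq D$. Suppose that $\mathbf g_1,\dots,\mathbf g_k\in G$ and $\mathbf Y=O(1)$ are random, that the tuple $(\mathbf g_1,\dots,\mathbf g_k,\mathbf Y)$ is independent of $\mm$, and that $\Prob(\mathbf g_i=\mathbf g_j)\ll 1/N$ for $i\neq j$. Then for any majorants $w_1,\dots,w_k$,
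$$\E\,\mathbf Y\,w_1(\mathbf g_1)\cdots w_k(\mathbf g_k)=\E\mathbf Y+o(1).$$
\end{lemma}

\begin{proof}
Average over $\mm$ first, and use axiom (iii) when the $\mathbf g_j$ are distinct. By axiom (iv), the remaining outcomes contribute $O(y^{u-1}/N)=o(1)$.
\end{proof}

We quote the following special case of~\cite[Theorem 1.1]{lachand}.

\begin{theorem}[Lachand]\label{lachand}
Let $F_1,\dots,F_k\colon\Z^d\to\Z$ be fixed affine-linear forms whose linear parts are non-zero and pairwise non-proportional. Let $\mathcal K\subset[-X,X]^d$ be a convex body on which all the $F_j$ take values in $[0,X]$. Then the number of $n\in\mathcal K\cap\Z^d$ for which every $F_j(n)$ is $X^{1/v}$-smooth equals $\rho(v)^k\operatorname{vol}(\mathcal K)+o(X^d)$ as $X\to\infty$, uniformly for $v\geq 1$ in any bounded range.
\end{theorem}

We always apply this with $X$ a large fixed multiple of $N$ and $X^{1/v}=y$, so that $v=u+o(1)$. Variables that are congruent to $1$ modulo $Q$ are first written as $1+Qn$. In particular $|\mathcal A|\gg N$. By~\eqref{no-wrap} the elements $[r\alpha]$ with $\alpha\in\mathcal A$ are distinct, so expanding the square and using Lemma~\ref{indep} gives
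\begin{equation}\label{Pnu}
\E\,|P_r\nu_c(\zz)-1|^2=o(1).
\end{equation}
Together with axioms (i) and (ii), this shows that
\begin{equation}\label{U-bounds}
\UU_{c,r}\geq 0,\qquad \E\,\UU_{c,r}\geq\delta,\qquad \E\,\UU_{c,r}^2\leq 1+o(1).
\end{equation}

Now assume the hypotheses of Theorem~\ref{criterion}. Let $T$ be the set of $(\alpha,\beta)\in\mathcal A^2$ for which all the $\ell_i(\alpha,\beta)$ are $y$-smooth. These values are coprime to $S$ by (b). Let $\ba_1,\ba_2,\bb_1,\bb_2$ be uniform on $\mathcal A$, and independent of each other and of $\mm,\zz$. By (a), the $4K+4$ forms $\alpha_e$, $\beta_{e'}$, $\ell_i(\alpha_e,\beta_{e'})$ with $e,e'\in\{1,2\}$ are pairwise non-proportional. Theorem~\ref{lachand} therefore shows that any given $k$ of the four pairs $(\ba_e,\bb_{e'})$ all lie in $T$ with probability $\rho(u)^{Kk}+o(1)$. Consequently $|T|\gg N^2$, and the bounded function $\sigma\coloneqq\frac{|\mathcal A|^2}{|T|}1_T-1$ on $\mathcal A^2$ satisfies
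\begin{equation}\label{box}
\E\prod_{e,e'\in\{1,2\}}\sigma(\ba_e,\bb_{e'})=o(1).
\end{equation}

Let $\bt$ be uniform on $T$ and independent of $\mm,\zz$. We call the elements of $\{1,\dots,K\}\times\{0,1,2\}$ \emph{vertices}, and attach to them the maps $T\to G$ given by
$$\tau_{i,0}\coloneqq[\ell_i(\alpha,\beta)],\qquad \tau_{i,1}\coloneqq[r_i\alpha\,\ell_i(\alpha,\beta)],\qquad \tau_{i,2}\coloneqq[r_i'\beta\,\ell_i(\alpha,\beta)].$$
The $3K$ polynomials in brackets are pairwise non-proportional, by (a). If $a,b$ are distinct vertices, then by~\eqref{no-wrap} a level set of $\tau_a-\tau_b$ lies on a plane curve of degree at most two, and so has $O(N)$ points. Thus
\begin{equation}\label{separated}
\max_{g\in G}\Prob\big(\tau_a(\bt)-\tau_b(\bt)=g\big)\ll 1/N\qquad(a\neq b).
\end{equation}

The auxiliary vertex $(i,0)$ carries no primality condition. Its purpose is to decouple the vertices $(i,1)$ and $(i,2)$.

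\begin{lemma}[Decoupling]\label{decouple}
Let $\kappa,F,F'$ be random functions with $|\kappa|\leq 1$, $|F|\ll w$ and $|F'|\ll w'$, where $w,w'$ are majorants. Then for each $i$,
$$\E\,\kappa(\zz+\tau_{i,0}(\bt))F(\zz+\tau_{i,1}(\bt))F'(\zz+\tau_{i,2}(\bt))=\E\,\kappa(\zz)\,P_{r_i}F(\zz)\,P_{r_i'}F'(\zz)+o(1).$$
\end{lemma}

\begin{proof}
Translate $\zz$ by $-\tau_{i,0}(\bt)$ on the left. The difference of the two expectations becomes
$$\E\,\sigma(\ba_1,\bb_1)\kappa(\zz)F(\zz+[r_i\ba_1])F'(\zz+[r_i'\bb_1]).$$
Apply Cauchy--Schwarz with weight $w$ to remove $\kappa F$, which duplicates $\bb_1$. Apply it again with weight $w'w'$ to remove the two copies of $F'$, which duplicates $\ba_1$. Both weights have expectation $1+o(1)$ by Lemma~\ref{indep}. The fourth power of the difference is therefore
$$\ll\E\prod_{e,e'\in\{1,2\}}\sigma(\ba_e,\bb_{e'})\prod_{e\in\{1,2\}}w(\zz+[r_i\ba_e])\,w'(\zz+[r_i'\bb_e]),$$
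which is $o(1)$ by Lemma~\ref{indep} and~\eqref{box}.
\end{proof}

\subsection{A generalized von Neumann inequality}

In this subsection only, $\bt$ may be any finitely supported random variable independent of $\mm,\zz$.

\begin{proposition}\label{gvn}
Let $1\leq k\leq 10$, and let $\tau_0,\dots,\tau_k$ be $G$-valued maps obeying~\eqref{separated}. Let $c$ be a centre and $w_1,\dots,w_k$ majorants. Then
\begin{equation}\label{gvn-eq}
\E\,(\nu_c-1)(\zz+\tau_0(\bt))\prod_{a=1}^kF_a(\zz+\tau_a(\bt))=o(1),
\end{equation}
uniformly over random functions with $|F_a|\leq w_a$.
\end{proposition}

\begin{proof}
Put $F_0\coloneqq\nu_c-1$, and let $\bt_1,\bt_2,\dots$ be independent copies of $\bt$, also independent of $\mm,\zz$. To a word $\omega\in\{0,\dots,k\}^s$ we attach the point
$$\zz_\omega\coloneqq\zz+\tau_{\omega_1}(\bt_1)+\dots+\tau_{\omega_s}(\bt_s).$$
If $\omega_j\neq\omega_j'$, then conditioning on all variables except $\bt_j$ and using~\eqref{separated} gives $\Prob(\zz_\omega=\zz_{\omega'})\ll 1/N$. So Lemma~\ref{indep} applies to any set of at most $D$ words of the same length.

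A \emph{configuration} is a set $\Omega\subset\{0,\dots,k\}^s$ in which each word has a label from $\{0,\dots,k,*\}$. A word $\omega$ with label $a\neq *$ carries the function $F_\omega=F_a$, and a word with label $*$ carries a majorant $F_\omega$. Set
$$I(\Omega)\coloneqq\E\prod_{\omega\in\Omega}F_\omega(\zz_\omega).$$
The left side of~\eqref{gvn-eq} corresponds to the configuration with $s=1$ in which each letter is its own label.

Let $1\leq j\leq s$ and $1\leq b\leq k$, and suppose that every $\omega\in\Omega$ with $\omega_j=b$ has label $b$ or $*$. The \emph{move} $(j,b)$ produces a configuration $\Omega'$ of words of length $s+1$ as follows.
\begin{itemize}
\item A word with $\omega_j=b$ is extended by the letter $b$. If its label was $b$, it now has label $*$ and carries $w_b$. Otherwise it keeps its label and function.
\item A word with $\omega_j=a\neq b$ is replaced by two words, which have $(a,b)$ and $(b,a)$ respectively in positions $(j,s+1)$ and agree with $\omega$ elsewhere. Both inherit the label and function of $\omega$.
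\end{itemize}
The resulting words are distinct. We claim that, provided $|\Omega|\leq D$,
\begin{equation}\label{cs-step}
I(\Omega)^2\leq(1+o(1))\,I(\Omega').
\end{equation}
To see this, translate $\zz$ by $-\tau_b(\bt_j)$. The factors with $\omega_j=b$ then no longer depend on $\bt_j$, and their product is bounded in absolute value by the corresponding product $\mathbf W$ of majorants. Writing $\mathbf V(\bt_j)$ for the product of the other factors, Cauchy--Schwarz gives
$$I(\Omega)^2\leq(\E\mathbf W)\cdot\E\,\mathbf W\,\mathbf V(\bt_j)\mathbf V(\bt_{s+1}).$$
The first factor is $1+o(1)$ by Lemma~\ref{indep}. The second becomes $I(\Omega')$ on translating $\zz$ by $\tau_b(\bt_j)+\tau_b(\bt_{s+1})$. This proves~\eqref{cs-step}.

We now remove the labels $b=1,\dots,k$ in turn. At the start of stage $b$ the following will hold:
\begin{quote}
The words have length $s=2^{b-1}$, no word has a label in $\{1,\dots,b-1\}$, and some word has label $0$. A word with label $a\neq *$ contains the letter $a$ exactly once, and its other letters lie in $\{1,\dots,b-1\}$.
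\end{quote}
This is true for $b=1$. Stage $b$ consists of the moves $(1,b),(2,b),\dots,(2^{b-1},b)$. When we come to the move $(j,b)$, position $j$ has not yet been changed during this stage. Hence any word with $b$ in that position has label $b$ or $*$, and the move is allowed. A word that starts the stage with label $b$ has the letter $b$ in some position $j\leq 2^{b-1}$, so all its descendants receive the label $*$ at the move $(j,b)$. A word with any other label $a\neq *$ keeps its label, and each move adds one letter $b$ to it. So the displayed statement holds at the start of stage $b+1$.

In total we make $2^k-1\leq 1023$ moves, so there are never more than $11\cdot 2^{1023}\leq D$ words. The final configuration $\Omega$ has only the labels $0$ and $*$, and the label $0$ occurs. Expand each factor $\nu_c-1$. By Lemma~\ref{indep}, $I(\Omega)$ becomes a sum of terms $\pm(1+o(1))$ with equally many of each sign. Thus $I(\Omega)=o(1)$, and~\eqref{gvn-eq} follows from~\eqref{cs-step}.
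\end{proof}

\subsection{Models with bounded second moment}

We return to the variable $\bt$ on $T$. Call $(i,1)$ and $(i,2)$ the \emph{prime vertices}. Write $f_a,\nu_a$ for $f_{c_i},\nu_{c_i}$ when $a=(i,1)$, and for $f_{c_i'},\nu_{c_i'}$ when $a=(i,2)$. Put $w_a\coloneqq(1+\nu_a)/2$ at a prime vertex, and $w_a\coloneqq 1$ at an auxiliary vertex.

For a given value of $\mm$, a \emph{dual function} at a prime vertex $a$ is a function
$$\psi(z)=\frac1{|T|}\sum_{t\in T}\prod_{b\in\mathcal B}F_b\big(z+\tau_b(t)-\tau_a(t)\big),$$
where $\mathcal B$ is a set of between one and five vertices other than $a$, and the $F_b$ are real functions with $|F_b|\leq w_b$. The convex hull $\mathcal D_a$ of the dual functions is a compact symmetric subset of $\R^G$ that depends on $\mm$. We construct our models by duality, following~\cite{gowers, rttv}.

\begin{lemma}[Dense model]\label{model}
For each prime vertex $a$ and each fixed $B\geq 1$ there is a random function $\tilde f_a$ with $|\tilde f_a|\leq B$ and
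$$\E\|\tilde f_a\|_2^2\leq 1+o(1),\qquad \E\sup_{\psi\in\mathcal D_a}|\langle f_a-\tilde f_a,\psi\rangle|\leq\frac1B+o(1).$$
\end{lemma}

\begin{proof}
Let $\bt'$ be an independent copy of $\bt$, and let $\mathcal B,\mathcal B'$ be two sets as above. Consider the following maps of the pair $(\bt,\bt')$:
\begin{equation}\label{star}
0,\qquad \tau_b(\bt)-\tau_a(\bt)\quad(b\in\mathcal B),\qquad \tau_b(\bt')-\tau_a(\bt')\quad(b\in\mathcal B').
\end{equation}
There are at most $11$ of them, and they again obey~\eqref{separated}. (To compare a map of $\bt$ with a map of $\bt'$, condition on $\bt'$.)

We apply Proposition~\ref{gvn} to these maps. The functions there may be chosen separately for each value of $\mm$, and may absorb a sign. Summing over the boundedly many pairs $\mathcal B,\mathcal B'$ and using bilinearity, we find that
$$\boldsymbol\eps\coloneqq\sup_{\psi,\psi'\in\mathcal D_a}|\langle\nu_a-1,\psi\psi'\rangle|\quad\text{satisfies}\quad\E\boldsymbol\eps=o(1).$$
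Put $\mathbf R\coloneqq\langle\nu_a,1\rangle^{1/2}$, so that $\E\mathbf R^2=1+o(1)$. For $\psi\in\mathcal D_a$, axiom (i) and Cauchy--Schwarz give
$$\langle f_a,\psi\rangle\leq\mathbf R\,\langle\nu_a,\psi^2\rangle^{1/2}\leq\mathbf R\|\psi\|_2+\mathbf R\boldsymbol\eps^{1/2}.$$
By the minimax theorem,
$$\min_{\|F\|_2\leq\mathbf R}\ \max_{\psi\in\mathcal D_a}\langle f_a-F,\psi\rangle=\max_{\psi\in\mathcal D_a}\big(\langle f_a,\psi\rangle-\mathbf R\|\psi\|_2\big)\leq\mathbf R\boldsymbol\eps^{1/2}.$$
Let $F$ attain the minimum, and set $\tilde f_a\coloneqq F1_{|F|\leq B}$.

To estimate the effect of the truncation, let $\psi_{\mathcal B}$ be the dual function with $F_b=w_b$ for all $b\in\mathcal B$. Lemma~\ref{indep} and the separation of the maps~\eqref{star} give $\E\|\psi_{\mathcal B}-1\|_2^2=o(1)$. Hence $H\coloneqq\sum_{\mathcal B}|\psi_{\mathcal B}-1|$ satisfies $\E\|H\|_2^2=o(1)$, and $|\psi|\leq 1+H$ for every $\psi\in\mathcal D_a$. Since $|F-\tilde f_a|\leq\min(F^2/B,|F|)$, we obtain
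$$\sup_{\psi\in\mathcal D_a}|\langle f_a-\tilde f_a,\psi\rangle|\leq\mathbf R\boldsymbol\eps^{1/2}+\frac{\mathbf R^2}{B}+\mathbf R\|H\|_2.$$
The lemma follows on taking expectations and using Cauchy--Schwarz.
\end{proof}

\subsection{Proof that the axioms imply Theorem~\ref{criterion}}

Put $\eps_0\coloneqq\eta^2/32$. List the prime vertices as $a_1,\dots,a_{2K}$, and define $B_0\coloneqq 1$ and $B_n\coloneqq 32B_{n-1}^3/\eps_0$. Let $\tilde f_{a_n}$ be given by Lemma~\ref{model} with $B=B_n$. Let $\kappa_i$ be the indicator function of
$$\big\{z\in G:\ P_{r_i}(\tilde f_{i,1}^{\,2})(z)\leq 8/\eta\big\}.$$
By Markov's inequality,
\begin{equation}\label{cutoff}
\Prob(\kappa_i(\zz)=0)\leq\eta/8+o(1).
\end{equation}
Define
$$\XX_i\coloneqq\kappa_i(\zz+\tau_{i,0}(\bt))\,f_{i,1}(\zz+\tau_{i,1}(\bt))\,f_{i,2}(\zz+\tau_{i,2}(\bt)),$$
and define $\tilde\XX_i$ in the same way with $\tilde f_{i,1},\tilde f_{i,2}$ in place of $f_{i,1},f_{i,2}$. We claim that for $i\neq j$,
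\begin{equation}\label{transfer}
|\E\XX_i-\E\tilde\XX_i|\leq\eps_0+o(1),\qquad|\E\XX_i\XX_j-\E\tilde\XX_i\tilde\XX_j|\leq\eps_0+o(1).
\end{equation}
Indeed, replace the functions $f_{a_n}$ that occur by their models one at a time, in increasing order of $n$. When $f_{a_n}$ is replaced, there are at most three other prime vertices $b$, and the function at each is bounded in absolute value by $2B_{n-1}w_b$. There are also at most two cutoffs. After translating $\zz$ by $-\tau_{a_n}(\bt)$, the change is therefore $8B_{n-1}^3\,\E\langle f_{a_n}-\tilde f_{a_n},\psi\rangle$ for a dual function $\psi$ depending on $\mm$. By Lemma~\ref{model} this is at most $\eps_0/4+o(1)$ in absolute value. There are at most four replacements, so~\eqref{transfer} holds.

Next we estimate the first two moments of $\tilde\XX_i$. By Lemma~\ref{decouple}, hypothesis (c), \eqref{Pnu} and~\eqref{cutoff},
\begin{align*}
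\E\XX_i&=\E\,\kappa_i(\zz)\UU_{c_i,r_i}\UU_{c_i',r_i'}+o(1)\\
&\geq\eta-\E\,(1-\kappa_i(\zz))\,P_{r_i}\nu_{c_i}(\zz)\,P_{r_i'}\nu_{c_i'}(\zz)-o(1)\geq\tfrac78\eta-o(1).
\end{align*}
So $\E\tilde\XX_i\geq\eta/2$ for large $y$, by~\eqref{transfer}. The models are bounded by fixed constants, so Lemma~\ref{decouple} also applies to their squares. By the definition of $\kappa_i$ it gives, for large $y$,
$$\E\tilde\XX_i^2=\E\,\kappa_i(\zz)\,P_{r_i}(\tilde f_{i,1}^{\,2})(\zz)\,P_{r_i'}(\tilde f_{i,2}^{\,2})(\zz)+o(1)\leq\frac8\eta\,\E\|\tilde f_{i,2}\|_2^2+o(1)\leq\frac9\eta.$$
Since $K\geq 72\eta^{-3}$, Cauchy--Schwarz now yields
$$\sum_{i\neq j}\E\tilde\XX_i\tilde\XX_j\geq\Big(\sum_i\E\tilde\XX_i\Big)^2-\sum_i\E\tilde\XX_i^2\geq\frac{K^2\eta^2}4-\frac{9K}\eta\geq\frac{K^2\eta^2}8.$$
Using~\eqref{transfer} again, we find $i\neq j$ with
\begin{equation}\label{positive}
\E\XX_i\XX_j\geq\eta^2/16.
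\end{equation}

It remains to pass from $G$ back to the integers. Write $\bt=(\ba,\bb)$, and let $\mathbf r$ range over the four rationals $r_k\ba\,\ell_k(\bt)$ and $r_k'\bb\,\ell_k(\bt)$ with $k=i,j$. Call $(\zz,\bt)$ \emph{bad} if two of the four points $\zz+[\mathbf r]$ coincide, or if $n(\zz+[\mathbf r])\neq\mathbf r\,n(\zz)$ for one of them. This event is independent of $\mm$, and has probability $o(1)$ by~\eqref{no-wrap} and~\eqref{separated}. By axiom (i) and Lemma~\ref{indep}, it contributes $o(1)$ to~\eqref{positive}.

Hence $\XX_i\XX_j>0$ for some outcome $(m,z,\alpha,\beta)$ that is not bad. Put $M\coloneqq m\,n(z)$. By axiom (i) the four numbers~\eqref{four} are prime. They have the form $c+m\,n(g)$ with bounded $c$, with $m>x$, and with four distinct $g$, so they are distinct. \qed

\subsection{Verification of the axioms}\label{axiom-sec}

We now prove Proposition~\ref{weights}, using a smoothed Selberg sieve as in~\cite[Appendix D]{gt2}. Fix once and for all a smooth function $\chi\colon\R\to\R$ supported on $[-1,1]$ with $\chi(0)=1$. Set
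$$I_\chi\coloneqq\int_0^\infty\chi'(t)^2\dd t\geq 1,\qquad W\coloneqq\prod_{p\leq y}p,\qquad R\coloneqq x^{1/(4D)},\qquad Z\coloneqq\frac{\varphi(W)\log R}{W I_\chi},$$
and define
$$\nu_c(g)\coloneqq Z\Bigg(\sum_{\substack{d\mid c+\mm n(g)\\(d,W)=1}}\mu(d)\chi\Big(\frac{\log d}{\log R}\Big)\Bigg)^2,\qquad f_c(g)\coloneqq Z\cdot 1_{c+\mm n(g)\text{ is prime}}.$$
If $c+\mm n(g)$ is prime then it exceeds $R$, and the inner sum equals $1$. This gives axiom (i).

\subsubsection*{Axiom (ii)}
We choose the sequence of $y$ so as to avoid exceptional zeros, by the argument of Maier~\cite{maier}. The Landau--Page theorem~\cite[Chapter 11]{mv} gives an absolute $c_0>0$ with the following property: for each $X\geq 2$, the $L$-functions of the real primitive characters of conductor at most $X$ have at most one real zero in total above $1-c_0/\log X$. Call $X$ \emph{good} if they have no real zero above $1-c_0/(2\log X)$. If $X$ is not good, the offending zero equals $1-c_0/(2\log X')$ for some $X'>X$, and then $X'$ is good. So we may let $y\to\infty$ with $\exp(y^2)$ good.

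For large $y$ the modulus $n=n(g)$ is at most $\exp(y^2)$, and it is coprime to $c$. The prime number theorem in progressions~\cite[Corollary 11.17]{mv} states that
$$\sum_{\substack{k\leq X\\k\equiv c\ (\mathrm{mod}\ n)}}\Lambda(k)=\frac{X+O(X^{\beta_1})}{\varphi(n)}+O\big(X\exp(-c_1\sqrt{\log X})\big),$$
where $c_1>0$ is absolute, and the term $X^{\beta_1}$ is present only if there is an exceptional real zero $\beta_1$ modulo $n$. For $X\geq x=\exp(y^6)$, the two errors are $O(\exp(-c_0y^4/2))$ and $O(\exp(y^2-c_1y^3))$ relative to the main term. Since $\log(xn)\sim\log x$, it follows that
$$\E f_c(g)=(1+o(1))\frac{Zn}{\varphi(n)\log x}=(1+o(1))\frac{\varphi(S)}{4DI_\chi S}.$$
Thus axiom (ii) holds with $\delta\coloneqq 1/(10DI_\chi)$.

\subsubsection*{Axioms (iii) and (iv)}
Write $n_j\coloneqq n(g_j)$. Fourier inversion applied to $e^t\chi(t)$ gives $\chi(t)=\int_\R\hat\chi(\xi)e^{-(1+i\xi)t}\dd\xi$ for a Schwartz function $\hat\chi$. On expanding the $k$ squares we get at most $R^{2k}\leq x^{1/2}$ non-zero terms. All the divisors involved are coprime to the $n_j$, so each term either vanishes or confines $\mm$ to one residue class. Replacing the probability of that class by its density costs $O(1/x)$. Therefore
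\begin{equation}\label{euler}
\E\prod_{j=1}^k\nu_{c_j}(g_j)=Z^k\int_{\R^{2k}}\prod_{p>y}\mathcal E_p\prod_{j=1}^k\hat\chi(\xi_j)\hat\chi(\xi_j')\dd\xi_j\dd\xi_j'+o(1),
\end{equation}
where $s_j\coloneqq(1+i\xi_j)/\log R$, $s_j'\coloneqq(1+i\xi_j')/\log R$, and
$$\mathcal E_p\coloneqq\frac1p\sum_{m\bmod p}\ \prod_{j:\,p\mid c_j+mn_j}(1-p^{-s_j})(1-p^{-s_j'}).$$
We always have $\mathcal E_p=1+O(p^{-1-1/\log R})$ with an absolute implied constant, even if absolute values are inserted in the expansion. This justifies the interchange of sum and integral. It also bounds the Euler product by $(\log x)^{O(1)}=y^{O(1)}$ with an absolute exponent. Since $Z\leq y^6$, axiom (iv) holds for some absolute $u$.

Suppose now that the $g_j$ are distinct. The $n_j$ are then distinct and coprime to $S$, while the $c_j$ are composed of primes dividing $S$. Hence
$$\Delta\coloneqq\prod_{j<j'}|c_jn_{j'}-c_{j'}n_j|$$
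is non-zero. It has $O(Ly)$ prime factors, so Mertens' theorem gives
\begin{equation}\label{disc}
\sum_{\substack{p\mid\Delta\\p>y}}\frac1p\leq\sum_{y<p\leq L^2y}\frac1p+O\Big(\frac1L\Big)=o(1).
\end{equation}
If $p>y$ does not divide $\Delta$, the $k$ forms $c_j+mn_j$ have distinct roots modulo $p$. Thus for all $p>y$,
$$\mathcal E_p=\Big(1+O\Big(\frac1{p^2}+\frac{1_{p\mid\Delta}}p\Big)\Big)\prod_{j=1}^k\frac{(1-p^{-1-s_j})(1-p^{-1-s_j'})}{1-p^{-1-s_j-s_j'}}.$$
By the rapid decay of $\hat\chi$ and the bound $y^{O(1)}$ above, we may restrict~\eqref{euler} to $|\xi_j|,|\xi_j'|\leq y$. In that range each $s\in\{s_j,s_j',s_j+s_j'\}$ has positive real part and is $O(y^{-5})$, so
$$\prod_{p>y}(1-p^{-1-s})=\frac1{\zeta(1+s)}\prod_{p\leq y}(1-p^{-1-s})^{-1}=(1+o(1))\frac{sW}{\varphi(W)}.$$
Combining these estimates with~\eqref{disc}, we obtain
$$Z^k\prod_{p>y}\mathcal E_p=(1+o(1))\,I_\chi^{-k}\prod_{j=1}^k\frac{(1+i\xi_j)(1+i\xi_j')}{2+i\xi_j+i\xi_j'}.$$
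Finally, writing $(2+i\xi+i\xi')^{-1}=\int_0^\infty e^{-(2+i\xi+i\xi')t}\dd t$ shows that
$$\int_{\R^2}\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\hat\chi(\xi)\hat\chi(\xi')\dd\xi\dd\xi'=I_\chi,$$
with absolute convergence. So~\eqref{euler} equals $1+o(1)$, which is axiom (iii). This completes the proofs of Proposition~\ref{weights} and Theorem~\ref{criterion}. \qed

\section{Application to balanced semiprimes}\label{rsa-sec}

In this section and the next we use the absolute constants
$$\eta\coloneqq\delta^2/2,\qquad K\coloneqq\lceil 72\eta^{-3}\rceil,\qquad J\coloneqq\lceil 8(K+1)/\delta^2\rceil.$$
We first prove Theorem~\ref{rsa-thm}.

\subsection{Choosing the centres}

Let $X\geq J$ be a large absolute integer, and set
$$\mathcal C\coloneqq\{1+jX!:1\leq j\leq J\},\qquad C\coloneqq\max\mathcal C,\qquad S=Q\coloneqq\prod_{c\in\mathcal C}c.$$
All prime factors of $S$ exceed $X$, so there are at most $\log S/\log X\ll JX$ of them. Their reciprocal sum is at most $\sum_{X<p\leq X^{3/2}}1/p+O(JX^{-1/2})$, which tends to $\log(3/2)$ as $X\to\infty$. We may therefore fix $X$ so that $\varphi(S)\geq S/2$. The non-zero differences of elements of $\mathcal C$ have no prime factor above $X$, and so are coprime to $S$.

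Fix $0<\theta<1/(2C)$. By~\eqref{U-bounds} and Cauchy--Schwarz,
$$\sum_{c,c'\in\mathcal C}\E\,\UU_{c,1}\UU_{c',1}\geq\delta^2J^2,$$
and each term is at most $2$ for large $y$. Hence at least $\delta^2J^2/4-J$ ordered pairs with $c\neq c'$ satisfy $\E\,\UU_{c,1}\UU_{c',1}\geq\eta$. Half of them have $c<c'$, and there are fewer than $J$ possible positive differences. So some difference $d>0$ occurs for at least $\delta^2J/8-1/2\geq K$ of these pairs.

After passing to a subsequence of $y$, we thus have a fixed $d$ and fixed distinct $c_1,\dots,c_K\in\mathcal C$ such that hypothesis (c) of Theorem~\ref{criterion} holds with $c_i'=c_i+d\in\mathcal C$ and $r_i=r_i'=1$.

\subsection{Conclusion of the argument}

Take
$$\ell_i(\alpha,\beta)\coloneqq c_i'\alpha-c_i\beta=d\alpha+c_i(\alpha-\beta).$$
The ratios $c_i'/c_i$ are distinct, which gives (a). On $[1,1+\theta]^2$ we have $|\ell_i/d-1|\leq 2C\theta<1$, and $\ell_i(1,1)=d$, which gives (b). For every large $y$ in our subsequence, Theorem~\ref{criterion} now supplies four distinct primes
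$$p_k=c_k+M\alpha\ell_k,\qquad p_k'=c_k'+M\beta\ell_k\qquad(k=i,j),$$
all exceeding $x$, where $\ell_k$ stands for $\ell_k(\alpha,\beta)$. In their determinant the terms in $M^2$ cancel, leaving
\begin{align*}
p_ip_j'-p_jp_i'&=c_ic_j'-c_jc_i'+M\big(\ell_i(c_j'\alpha-c_j\beta)-\ell_j(c_i'\alpha-c_i\beta)\big)\\
&=d(c_i-c_j).
\end{align*}
After interchanging $i$ and $j$ if necessary, this is an integer between $1$ and $C^2$. Moreover, each of the four primes equals $(1+O(C\theta)+o(1))MdN^2$, with an absolute implied constant.

Letting $y\to\infty$, we find for each small $\theta$ some $h\leq C^2$ for which $p_1p_2-p_3p_4=h$ has infinitely many solutions in distinct primes with $\max p_i/\min p_i\leq 1+O(C\theta)$. Since $C$ does not depend on $\theta$, one value of $h$ occurs for arbitrarily small $\theta$. This proves Theorem~\ref{rsa-thm}. \qed

\section{Application to the Carmichael function}\label{lambda-sec}

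We now prove Theorem~\ref{lambda-thm}, by solving~\eqref{main-eq} with $B=A+1$ and right-hand side $1$.

\subsection{Selecting parameters}

As in~\cite{hb}, we start from distinct natural numbers $d_1,\dots,d_J$ such that $d_i-d_j$ divides $d_i$ whenever $i\neq j$. They exist by induction on $J$: if $d_1,\dots,d_J$ have this property and $\Pi$ is their product, then so do $\Pi,\Pi+d_1,\dots,\Pi+d_J$. Take
$$S\coloneqq 1,\qquad Q\coloneqq d_1\cdots d_J>1,\qquad\theta\coloneqq 1.$$
The only centre is $1$, and we abbreviate $\UU_{1,r}$ to $\UU_r$.

Let $Y$ be a large fixed integer, and let $\Phi$ be the set of products $\prod_{q\mid Q}q^{e_q}$ with $1\leq e_q\leq Y$. Call a pair $(\gamma,\gamma')\in\Phi^2$ \emph{generic} if
\begin{equation}\label{generic}
\gamma/\gamma'\notin[1/2,2Q]\qquad\text{and}\qquad|v_q(\gamma/\gamma')|>v_q(Q)\quad\text{for all }q\mid Q.
\end{equation}
Each of these conditions excludes $O_Q(1)$ values of one exponent once the others are given. So the proportion of non-generic pairs is $O_Q(1/Y)$. Likewise, the symmetric difference of $\Phi$ and $d_i^{-1}\Phi$ has size $O_Q(|\Phi|/Y)$. By~\eqref{U-bounds} we deduce, for each $i$ and for large $y$, that
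$$\frac1{|\Phi|^2}\sum_{\gamma,\gamma'\in\Phi}\E\,\UU_{\gamma/d_i}\UU_{\gamma'}=\E\Big(\frac1{|\Phi|}\sum_{\gamma\in\Phi}\UU_\gamma\Big)^2+O_Q\Big(\frac1Y\Big)\geq\delta^2-O_Q\Big(\frac1Y\Big).$$
Every expectation on the left lies in $[0,2]$. If $Y$ is large enough in terms of $Q$, there is therefore a generic pair for which the average of $\E\,\UU_{\gamma/d_i}\UU_{\gamma'}$ over $1\leq i\leq J$ is at least $3\delta^2/4$. For this pair, at least $\delta^2J/8\geq K$ indices satisfy
$$\E\,\UU_{\gamma/d_i}\UU_{\gamma'}\geq\eta.$$
Passing to a subsequence and relabelling, we may assume that $\gamma,\gamma'$ are fixed and that this holds for $1\leq i\leq K$.

By the first condition in~\eqref{generic}, the forms $\gamma\alpha-d_i\gamma'\beta$ are either all positive or all negative on $[1,2]^2$. Choosing the common sign accordingly, we may apply Theorem~\ref{criterion} with
$$c_i=c_i'=1,\qquad r_i=\gamma/d_i,\qquad r_i'=\gamma',\qquad\ell_i=\pm(\gamma\alpha-d_i\gamma'\beta).$$
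Write $a\coloneqq\gamma\alpha$ and $b\coloneqq\gamma'\beta$, so that $\ell_k=\pm(a-d_kb)$. For every large $y$ in our subsequence we obtain indices with $d_i>d_j$ and four distinct primes
$$p_k=1+Ma\ell_k/d_k,\qquad p_k'=1+Mb\ell_k\qquad(k=i,j).$$

\subsection{Conclusion of the argument}

As before,
$$d_ip_ip_j'-d_jp_jp_i'=d_i-d_j+M\big(\ell_i(a-d_jb)-\ell_j(a-d_ib)\big)=d_i-d_j.$$
Let $A\coloneqq d_j/(d_i-d_j)$, which is a natural number not exceeding $Q$. Dividing by $d_i-d_j$, we get consecutive integers
\begin{equation}\label{consecutive}
n\coloneqq Ap_jp_i',\qquad n+1=(A+1)p_ip_j'.
\end{equation}

We claim that
\begin{equation}\label{lcm}
\lcm(p_i-1,p_j'-1)=\lcm(p_j-1,p_i'-1).
\end{equation}
Let $q$ be any prime and write $v=v_q$. It suffices to show that
$$\max\big(v(a\ell_i/d_i),\,v(b\ell_j)\big)$$
is unchanged when $i$ and $j$ are interchanged. Since $\alpha\equiv\beta\equiv 1\pmod Q$, condition~\eqref{generic} leaves only three cases.
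\begin{itemize}
\item If $v(a)>v(b)+v(Q)$, then $v(\ell_k)=v(d_kb)$ for each $k$. The two entries are $v(ab)$ and $v(d_jb^2)$, so the maximum is $v(ab)$.
\item If $v(a)<v(b)$, then $v(\ell_k)=v(a)$ for each $k$. The two entries are $v(a^2/d_i)$ and $v(ab)$, so the maximum is again $v(ab)$.
\item If $q\nmid Q$ and $v(a)=v(b)$, the maximum is $v(a)+\max(v(\ell_i),v(\ell_j))$.
\end{itemize}
Each answer is symmetric in $i$ and $j$, which proves~\eqref{lcm}.

Finally, fix $h\geq 1$. For large $y$ the four primes exceed $h(A+1)$. Also $\lambda(hA)$ and $\lambda(h(A+1))$ are bounded, so they divide $\prod_{p\leq y}p^L$, and hence divide $M$, $p_i'-1$ and $p_j'-1$. By~\eqref{consecutive}, \eqref{lcm} and the Chinese remainder theorem,
$$\lambda(hn)=\lcm(p_j-1,p_i'-1)=\lcm(p_i-1,p_j'-1)=\lambda(hn+h).$$
Since $n>x\to\infty$, this proves Theorem~\ref{lambda-thm}. \qed

\begin{remark}
The same primes also give
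$$\varphi(Qd_ip_ip_j')=\varphi(Q)M^2ab\,\ell_i\ell_j=\varphi(Qd_jp_jp_i'),$$
and the two arguments differ by $Q(d_i-d_j)$. So for some fixed $h$, the equation $\varphi(n)=\varphi(n+h)$ has infinitely many solutions outside the families of Graham, Holt and Pomerance~\cite{ghp}, in which $n$ is a bounded multiple of a prime. The factor $Q$ cannot be dropped here, and we obtain nothing about $\varphi(n)=\varphi(n+1)$.
\end{remark}

\end{document}
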